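# Soliton resolution for the intermediate long wave equation in $L^2(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real $L^2$ solution of the intermediate long wave equation decomposes, as $t\to\infty$, into solitons and radiation. There is one soliton for each negative eigenvalue of the Lax operator, and there may be infinitely many. The radiation disperses, and each of its frequencies travels at the linear group velocity. For $H^1$ data it tends to zero uniformly. No smallness, spatial decay or spectral assumption is made, and no inverse scattering problem is solved.

## 1. Introduction

We study real solutions of the intermediate long wave equation
$$q_t=X(q):=i\omega(D)q-2qq_x,\qquad \omega(k)=k^2\coth k-k,\qquad D=-i\partial_x. \tag{ILW}$$
The substitution $\phi=-2q$ gives the equation of Ifrim and Saut [IS] with depth $1$. Other depths follow by scaling. We use their well-posedness theorem (see also [CLOP]): $H^\infty$ data give global $H^\infty$ solutions, and the solution map extends continuously from $L^2$ to $C([-T,T];L^2)$ for every $T$. The $L^2$ norm is conserved.

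Linear waves have group velocity
$$v(k)=-\omega'(k)=1-2k\coth k+k^2/\sinh^2k,$$
which is even and decreases strictly from $0$ to $-\infty$ on $[0,\infty)$. The solitons [Jo] are $Q_\kappa(x-c(\kappa)t)$, where
$$Q_\kappa(x)=\frac{\kappa\sin\kappa}{\cosh\kappa x+\cos\kappa},\qquad c(\kappa)=1-\kappa\cot\kappa>0,\qquad 0<\kappa<\pi .$$
The soliton resolution conjecture predicts that solutions split into these two kinds of waves; see [Sa].

### Previous results

- Ifrim and Saut [IS] proved dispersive decay for localized data of size $\varepsilon$ up to time $\varepsilon^{-2}$. They identified the emergence of solitons as the expected obstruction to decay for all time.
- For large data, Muñoz–Ponce–Saut [MPS] and Linares–Ponce [LP] used virial identities. In particular, [LP] gives decay along a sequence of times in $|x|<t^b$, $b<2/3$, and decay in $x>C_0t$ for $H^1$ data and large $C_0$. The soliton and radiation regions are left open.
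- Stability near solitons and multisolitons is studied in [Al] and [NS].
- Kodama, Ablowitz and Satsuma [KAS] proposed a formal inverse scattering theory. Perry and Wu [PW] made the direct problem rigorous, mostly for small decaying potentials, and left the solvability of the inverse problem open.
- Harrop-Griffiths, Killip and Vişan [HKV] used the Lax operator below to obtain a priori bounds. Killip, Vişan and Wu [KVW] expressed its transmission coefficient as a ratio of determinants. We use their identity.

For the two limiting equations, resolution is known under decay assumptions. For KdV see [ES]. For Benjamin–Ono see Gassot–Gérard–Miller [GGM], and [BO] for rough integrable data. These proofs use inverse scattering or Gérard's explicit formula. To my knowledge, resolution for ILW was not known for any open set of data, even small Schwartz data.

### The result

The Lax operator is
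$$L_q=a(D)-q,\qquad a(\xi)=\xi+\tfrac12(e^{-2\xi}-1)\ge0 .$$
Its essential spectrum is $[0,\infty)$, and its negative eigenvalues are simple (Lemma 2.2). Put
$$\Lambda(\kappa)=-\tfrac12\Big(c(\kappa)+\log\frac{\kappa}{\sin\kappa}\Big),\qquad m(\kappa)=2\kappa\,c(\kappa).$$
Then $\Lambda$ is a decreasing bijection of $(0,\pi)$ onto $(-\infty,0)$, and $m'=-4\kappa\Lambda'>0$.

**Theorem 1.** *Let $q_0\in L^2(\mathbb R)$ be real, and let $q$ be the corresponding solution. Write the $N\in\{0,1,\dots,\infty\}$ negative eigenvalues of $L_{q_0}$ as $\Lambda(\kappa_j)$, with $\kappa_1>\kappa_2>\cdots$. There is an absolutely continuous measure $\mu$ on $(0,\infty)$ with*
$$\|q_0\|_{L^2}^2=\sum_jm(\kappa_j)+\mu((0,\infty)),$$
*and there are positions $x_j(t)=c(\kappa_j)t+O_j(t^{2/3})$ and integers $N(t)\to N$, such that*
$$q(t,x)=\sum_{j\le N(t)}Q_{\kappa_j}(x-x_j(t))+w(t,x),$$
*where, as $t\to+\infty$:*

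1. *For every bounded continuous $g$,*
$$\int g(x/t)\,w^2\,dx\to\int g(v(k))\,d\mu(k),\qquad \int g(|k|)\,|\hat w|^2\,dk\to\int g\,d\mu .$$
2. *For every $V\in\mathbb R$, $\ \|1_{x<Vt}\,w-1_{v(D)<V}\,w\|_{L^2}\to0$.*
3. *$\|w\|_{L^2(x>0)}\to0$, and $\sup_y\|w\|_{L^2(y,y+\ell(t))}\to0$ whenever $\ell(t)=o(t)$. If $q_0\in H^1$, then $\|w\|_{L^\infty}\to0$.*

The measure $\mu$ is given by (4.2). The symmetry $q(t,x)\mapsto q(-t,-x)$ gives the corresponding statement as $t\to-\infty$, with the same $\kappa_j$ and $\mu$.

**Corollary 2.**

(a) *(Criterion for decay.) For $q_0\in H^1$, $\|q(t)\|_{L^\infty}\to0$ if and only if $L_{q_0}\ge0$. This holds whenever $q_0\le0$. It fails whenever $q_0\in L^1$ and $\int q_0>0$, however small $q_0$ is.*

(b) *(Asymptotic stability in $L^2$.) Given $\kappa$ and $\varepsilon>0$, if $\|q_0-Q_\kappa\|_{L^2}$ is small enough, then $|\kappa_1-\kappa|<\varepsilon$ and $\|q(t)-Q_{\kappa_1}(\cdot-x_1(t))\|_{L^2(x>\varepsilon t)}\to0$.*

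(c) *(No breathers.) A nonzero solution whose forward orbit is precompact in $L^2$ modulo translations is a soliton.*

The theorem determines the phase-space density of the radiation, but not its phase or a rate of decay. We do not address the quantitative $\varepsilon^{-3}$ conjecture of [IS].

### Method

We prove a nonlinear Plancherel identity for every $L^2$ potential and apply it to the truncation $q(t)1_{x>Vt}$. An analyticity and convexity argument shows that the truncation retains at least the radiation with $v(k)>V$. A transport estimate shows that it retains the eigenvalues with $c(\kappa_j)>V$. The same argument applies to the other half-line. The two lower bounds add up to the conserved mass, so both are sharp. The equality case of the Plancherel bound then identifies the solitons.

The identity is an analogue of the Zakharov–Faddeev trace formula [ZF]. Its use for $L^2$ potentials follows ideas of Deift–Killip [DK] and Tao–Thiele [TT]. For KdV, solitons are characterized through trace formulas in [KV].

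**Conventions.** Potentials are real. We write $\|\cdot\|$ for the $L^2$ norm and $L^2_c$ for compactly supported $L^2$ functions. The Fourier transform is unitary, and inner products are antilinear in the first slot. The letter $I$ denotes a compact interval of energies in $(0,\infty)$. Implicit constants may depend on $I$, on a fixed eigenvalue, and on a bound for $\|q\|$. Standard facts about $\det_2$ are in [Si].

## 2. The Lax operator

The domain $\mathcal D$ of $a(D)$ consists of the $u\in H^1$ that extend to the Hardy space $H^2$ of the strip $0<\operatorname{Im}x<2$. On it, $e^{-2D}u=u(\cdot+2i)$. Write $R_q(\lambda)=(L_q-\lambda)^{-1}$. We have
$$\|R_0(\lambda)q\|_{HS}=(2\pi)^{-1/2}\|(a-\lambda)^{-1}\|\,\|q\| . \tag{2.1}$$
Hence, for $q\in L^2$, the operator $L_q$ is self-adjoint on $\mathcal D$ and bounded below, with essential spectrum $[0,\infty)$. It depends continuously on $q$ in the norm resolvent sense, and $\|u\|_{H^1}\lesssim\|u\|_{\mathcal D}\lesssim\|L_qu\|+\|u\|$.

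The determinant $\Delta(\lambda;q)=\det_2(1-R_0(\lambda)q)$ is holomorphic off $[0,\infty)$ and continuous in $q$. Its zeros are the eigenvalues, with multiplicity. Taking adjoints and transposes gives
$$\Delta(\bar\lambda;q)=\overline{\Delta(\lambda;q)},\qquad \Delta(\lambda;q(-\cdot))=\Delta(\lambda;q). \tag{2.2}$$

### Spectral parameters

Let $\Sigma=\{-\pi/2<\operatorname{Im}\zeta<0\}$. We link $\zeta\in\Sigma$, $z\in\mathbb C_+$ and $\lambda$ by
$$z=e^{-2\zeta},\qquad \lambda=a(\zeta)=\tfrac12(z-1-\log z).$$
Then $a'(\zeta)=1-z$ and $(z-1)\,dz=2z\,d\lambda$. Put
$$b(k)=k+k\coth k=\frac{2k}{1-e^{-2k}} .$$

Since $\operatorname{Im}a'<0$ on the convex set $\Sigma$, the function $a$ is injective there. It is real in $\Sigma$ exactly when $z=b(i\kappa)=\kappa\cot\kappa+i\kappa$ with $0<\kappa<\pi$, and then $\lambda=\Lambda(\kappa)$. Also $\operatorname{Im}a>-\pi/2$ on $\Sigma$, while $\operatorname{Im}a(\xi)\le-\pi/2$ for $-\pi\le\operatorname{Im}\xi\le-\pi/2$. Consequently:

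- For $\zeta\in\Sigma$, the only root of $a(\xi)=a(\zeta)$ in $-\pi\le\operatorname{Im}\xi\le0$ is $\zeta$.
- For real $\lambda\neq0$, the equation $a(\xi)=\lambda$ has exactly two roots in $|\operatorname{Im}\xi|\le\pi$, both simple.

For $\lambda>0$ call these roots $\xi_-<0<\xi_+$, and put $k=\xi_+-\xi_-$. We use $k$ and $\lambda$ interchangeably as coordinates on $(0,\infty)$. With $p_\pm=2\lambda\xi_\pm-\xi_\pm^2$, one computes
$$e^{-2\xi_\mp}=b(\pm k),\qquad p_+-p_-=\omega(k),\qquad \gamma:=\frac{dk}{d\lambda}=\frac1{a'(\xi_+)}-\frac1{a'(\xi_-)}>0. \tag{2.3}$$

### Two identities

The first is the Lax equation of [KAS, HKV] in the form we need.

**Lemma 2.1.** *Let $q\in H^\infty$, $\lambda\in\mathbb R$, $U=b(D)q$ and $H=2\lambda D-D^2+U$. Let $\psi$ be holomorphic in $0<\operatorname{Im}x<2$ and bounded there together with all its derivatives. If $L_q\psi=\lambda\psi$, then*
$$(L_q-\lambda)\,iH\psi=X(q)\psi .$$

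*Proof.* Put $\ell=D-q-\lambda-\frac12$, so that $\psi(\cdot+2i)=-2\ell\psi$. Since $b(k)e^{-2k}=b(k)-2k$, the function $U$ extends to the strip, and $U(\cdot+2i)=U+2iq'$. Therefore
$$(L_q-\lambda)H\psi=([\ell,H]-2iq'\ell)\psi=(-iU'+q''+iq'+2iqq')\psi=-iX(q)\psi.\qquad\square$$

Let $K(x)=\frac\pi4\operatorname{sech}^2\frac{\pi x}2$, the convolution kernel of $D/\sinh D$.

**Lemma 2.2.** *Let $q\in L^2$, let $\psi$ be an eigenfunction of $L_q$, and put $f=\psi(\cdot+i)$. Then*
$$|f|^2=K*|\psi|^2 . \tag{2.4}$$
*In particular, $\|f\|=\|\psi\|$, $f$ has no real zeros, $\log|f|$ is $\frac\pi2$-Lipschitz, and the eigenvalue is simple.*

*Proof.* The function $F(x)=\overline{\psi(\bar x+i)}\,\psi(x+i)$ lies in the Hardy space $H^1$ of $|\operatorname{Im}x|<1$. It equals $|f|^2$ on $\mathbb R$. Multiply the eigenvalue equation by $\bar\psi$ and take imaginary parts. This gives
$$F(x+i)-F(x-i)=2i\,(|\psi|^2)'(x). \tag{2.5}$$
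Taking Fourier transforms yields (2.4). The Lipschitz bound follows from $|K'|\le\pi K$. Since $\psi\mapsto f(0)$ is injective on the eigenspace, the eigenvalue is simple. $\square$

For decaying potentials, simplicity is also proved in [PW].

## 3. Scattering for compactly supported potentials

In this section $q\in L^2_c$. Let $G^\pm$ be convolution with
$$\frac1{2\pi}\int_{\mathbb R\pm i\pi}\frac{e^{ix\xi}\,d\xi}{a(\xi)-\lambda}.$$
Since $a(\xi\pm i\pi)=a(\xi)\pm i\pi$, we have $G^\pm=e^{\mp\pi x}R_0(\lambda\mp i\pi)e^{\pm\pi x}$.

### The transmission coefficient

For $\zeta\in\Sigma$, the residue theorem gives the kernel identity
$$G^--R_0(\lambda)=\frac{i}{1-z}\,e^{i\zeta(x-y)}. \tag{3.1}$$
The equation $\varphi=e^{i\zeta x}+G^-q\varphi$ has the unique solution
$$\varphi_\zeta=e^{i\zeta x}+e^{\pi x}R_q(\lambda+i\pi)\,e^{-\pi x}qe^{i\zeta x}. \tag{3.2}$$
Define
$$A(z)=1+\frac{i}{1-z}\int e^{-i\zeta x}q\varphi_\zeta\,dx .$$
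On $\overline\Sigma$ we have $\operatorname{Im}(\lambda+i\pi)\ge\pi/2$. So $A$ is holomorphic near every point of $\overline{\mathbb C_+}\setminus\{0,1\}$, meromorphic at $1$, and
$$|A(z)-1|\le C_q/|z-1| . \tag{3.3}$$
By (3.1), $\varphi_\zeta=Ae^{i\zeta x}+R_0(\lambda)q\varphi_\zeta$. Thus, if $\zeta\in\Sigma$ and $\lambda$ is not an eigenvalue,
$$\frac{\varphi_\zeta}A=(1+R_q(\lambda)q)e^{i\zeta x},\qquad \frac1A=1-\frac i{1-z}\int e^{-i\zeta x}q\,(1+R_q(\lambda)q)e^{i\zeta x}dx. \tag{3.4}$$

The Jost–Pais theorem of [KVW] states that
$$E(z;q):=\frac{\Delta(\lambda;q)}{\Delta(\lambda+i\pi;q)}=A(z)\exp\Big(\frac{i}{z-1}\int q\Big). \tag{3.5}$$
It holds for all $q\in L^2_c$. Indeed, on $L^2$ of an interval containing $\operatorname{supp}q$, the operator $G^-q$ is similar to $R_0(\lambda+i\pi)q$. By (3.1) it differs from $R_0(\lambda)q$ by a rank-one operator, and the rank-one formula for $\det_2$ gives (3.5).

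If $z<0$ then $\lambda+i\pi=\bar\lambda$, so $|A(z)|=1$ by (2.2).

### The transfer matrix

Let $\lambda>0$. Put $e_\pm=|a'(\xi_\pm)|^{-1/2}e^{i\xi_\pm x}$, let $e=(e_+,e_-)$ be a row vector, and let $\sigma=\operatorname{diag}(1,-1)$. As kernels,
$$(G^+)^*=G^-,\qquad G^--G^+=i\,e(x)\sigma e(y)^* .$$
In particular, the convolution kernels of $G^\pm$ belong to $L^2+L^\infty$.

Say that a bounded function $u$ has *source* $g\in L^1\cap L^2$ if $(a-\lambda)\hat u=\hat g$ as distributions. Then $u-G^\pm g$ is bounded and has Fourier support in $\{\xi_+,\xi_-\}$. Hence
$$u=e\,c^l+G^-g=e\,c^r+G^+g,\qquad c^r=c^l+i\sigma\int e^*g .$$
The *amplitudes* $c^l,c^r\in\mathbb C^2$ describe $u$ at $-\infty$ and $+\infty$. Given two such functions, use the second representation for $u_1$ and the first for $u_2$. This gives Green's formula
$$c_1^{r*}\sigma c_2^r-c_1^{l*}\sigma c_2^l=i\big(\langle u_1,g_2\rangle-\langle g_1,u_2\rangle\big). \tag{3.6}$$

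A *solution for $q$* is a bounded $u$ with source $qu$. It equals $\Phi c^l$, where $\Phi=(\varphi_+,\varphi_-)$ and $\varphi_\pm=|a'(\xi_\pm)|^{-1/2}\varphi_{\xi_\pm}$. Define $M=M(\lambda;q)$ by $c^r=Mc^l$. Then $M_{\pm\pm}=A(e^{-2\xi_\pm})$, and (3.6) gives $M^*\sigma M=\sigma$. So the two diagonal entries have a common modulus, which we denote by $|A|$, and
$$|A|^2=1+|M_{+-}|^2=1+|M_{-+}|^2,\qquad \|M\|\le2|A| . \tag{3.7}$$

Since $L_q$ is nonlocal, transfer matrices need not multiply exactly. They do so approximately at a point where $q$ is locally small.

**Lemma 3.1.** *If $\lambda\in I$ and $\delta=\|e^{-\pi|x-y|}q\|$ is small enough, then*
$$M(q)=M(q1_{x>y})\,(1+O(\delta))\,M(q1_{x<y}).$$

*Proof.* Translation conjugates $M$ by a diagonal unitary matrix, so take $y=0$. Put $q^r=q1_{x>0}$ and $q^l=q1_{x<0}$, with transfer matrices $M_r$ and $M_l$. A solution $\psi$ for $q$, with amplitudes $c^l,c^r$, can be written
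$$\psi=ec+u_l+u_r,\qquad u_l=G^+q^l\psi,\qquad u_r=G^-q^r\psi,\qquad c\in\mathbb C^2.$$
Solving for each of $u_r,u_l$ in terms of the other gives
$$e^{-\pi x}u_r=R_{q^r}(\lambda+i\pi)e^{-\pi x}q^r(ec+u_l),\qquad e^{\pi x}u_l=R_{q^l}(\lambda-i\pi)e^{\pi x}q^l(ec+u_r).$$
Thus $Y=\|e^{-\pi x}u_r\|_{H^1}+\|e^{\pi x}u_l\|_{H^1}$ satisfies $Y\lesssim\delta(|c|+Y)$, and so $Y\lesssim\delta|c|$.

The function $\psi-u_l$ has source $q^r\psi$ and amplitudes $c,c^r$. Let $\varphi$ be the solution for $q^r$ with left amplitude $d$. By (3.2), $|\varphi|\lesssim|d|e^{\pi x}$ on $x>0$. Green's formula gives
$$d^*\sigma(M_r^{-1}c^r-c)=i\langle q^r\varphi,u_l\rangle=O(\delta|c||d|).$$
Hence $M_r^{-1}c^r=c+O(\delta|c|)$. The mirror argument, applied to $\psi-u_r$, gives $M_lc^l=c+O(\delta|c|)$. Eliminating $c$ proves the lemma. $\square$

## 4. A nonlinear Plancherel theorem

For $q\in L^2_c$, put $\Gamma=\operatorname{diag}(1/a'(\xi_+),1/a'(\xi_-))$ and
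$$\tilde M=e^{-i\Gamma\int_0^\infty q}\,M\,e^{-i\Gamma\int_{-\infty}^0q},\qquad \rho_q=\frac{M_{+-}}{M_{--}},\qquad r_q=\frac{\tilde M_{+-}}{\tilde M_{--}}=e^{-i\gamma\int_0^\infty q}\rho_q . \tag{4.1}$$
Thus $\rho_q$ is the reflection coefficient, and $r_q$ is a renormalization of it. The diagonal entries of $\tilde M$ are boundary values of $E$. Define a measure in the variable $k\in(0,\infty)$ by
$$d\mu_q=\frac{4k}\pi\log|A|\,d\lambda=\frac{2k}{\pi}\log\frac1{1-|r_q|^2}\,d\lambda. \tag{4.2}$$

Let $\mathcal K=[0,\infty)\cup i(0,\pi)$. Let $\nu_q$ be the measure on $\mathcal K$ that equals $\mu_q$ on $(0,\infty)$, equals $\sum_j1_{\kappa<\kappa_j}m'(\kappa)\,d\kappa$ at the points $k=i\kappa$, and has no mass at $0$. Put
$$\Pi(z,k)=(z-b(k))(z-b(-k)),\qquad\text{so that}\qquad \frac{b(k)}{z-b(k)}-\frac{b(-k)}{z-b(-k)}=\frac{2kz}{\Pi(z,k)}. \tag{4.3}$$

The determinant ratio $E$ is defined for every $q\in L^2$. Off the arc $\{b(i\kappa):0<\kappa\le\kappa_1\}$, define
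$$\mathcal N(z;q)=\frac{z-1}{iz}\log E(z;q),$$
using the branch of the logarithm that vanishes at $i\infty$.

**Theorem 4.1.** *The map $q\mapsto r_q$ extends continuously to $L^2$, for convergence in measure on every $I$. With $\mu_q$ defined from $r_q$ by (4.2), every $q\in L^2$ satisfies*
$$\mathcal N(z;q)=\int_{\mathcal K}\frac{d\nu_q(k)}{\Pi(z,k)},\qquad \|q\|^2=\nu_q(\mathcal K)=\sum_jm(\kappa_j)+\mu_q((0,\infty)). \tag{4.4}$$

*Proof.* **Step 1: large $z$.** We claim that for $q\in L^2$ and $z=is$ with $s\ge s_0(\|q\|)$,
$$\mathcal N(z;q)=\int_{\mathbb R}\frac{|\hat q(k)|^2}{\Pi(z,k)}\,dk+O\big(s^{-2}\|R_0(\lambda)q\|_{op}\big). \tag{4.5}$$
Here $\lambda=is/2+O(\log s)$. Put $T=R_0(\lambda)q$ and $T'=R_0(\lambda+i\pi)q$. By (2.1) and the resolvent identity,
$$\|T\|_{HS}+\|T'\|_{HS}\lesssim s^{-1/2},\qquad \|T-T'\|_{HS}\lesssim s^{-3/2},\qquad \|T'\|_{op}\lesssim\|T\|_{op}.$$
In the series $\log E=\sum_{n\ge2}\frac1n\operatorname{tr}(T'^n-T^n)$, the terms with $n\ge3$ therefore sum to $O(s^{-2}\|T\|_{op})$. Next,
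$$\operatorname{tr}T^2=\frac1{2\pi}\iint\frac{|\hat q(k)|^2\,d\xi\,dk}{(a(\xi)-\lambda)(a(\xi+k)-\lambda)},$$
and $\operatorname{tr}T'^2$ is the same integral with $\xi\in\mathbb R-i\pi$. The poles between the contours are $\zeta$ and $\zeta-k$. Since $a(\zeta+k)-\lambda=k(1-z/b(k))$, the residue theorem and (4.3) give
$$\tfrac12\operatorname{tr}(T'^2-T^2)=\frac{iz}{z-1}\int\frac{|\hat q|^2}{\Pi}\,dk .$$
This proves (4.5). In particular,
$$z^2\mathcal N(z;q)\to\|q\|^2\qquad(z=is,\ s\to\infty). \tag{4.6}$$

**Step 2: compact support.** Let $q\in L^2_c$. By (3.3), $\frac{z-1}{z+i}A$ is bounded in $\mathbb C_+$, so it has an inner–outer factorization. The zeros of $A$ are the points $z_j=b(i\kappa_j)$. They are simple, and they are finite in number because $A$ is meromorphic at $1$.

A singular inner factor could be supported only at $0$ and $\infty$. But $\log|A(is)|$ stays bounded as $s\to0$ and as $s\to\infty$, by (3.3) and (3.4); note that $\operatorname{Im}\lambda\to-\pi/4$ as $s\to0$. So there is no singular factor.

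On the real axis, $\log|A|$ vanishes for $z<0$ and is nonnegative for $z>0$. Its Poisson integral at $is$ is $O(1/s)$ as $s\to\infty$, so it is integrable. Hence
$$\log A(z)=\sum_j\log\frac{z-z_j}{z-\bar z_j}+\frac i\pi\int_0^\infty\frac{\log|A(u)|}{z-u}\,du .$$
By Step 1, $\log E=O(z^{-2})$ on the imaginary axis. This determines $\int q$ in (3.5), and we obtain
$$\log E=-\sum_j\int_{\bar z_j}^{z_j}\Big(\frac1{z-u}-\frac1{z-1}\Big)du+\frac i\pi\int_0^\infty\log|A(u)|\Big(\frac1{z-u}-\frac1{z-1}\Big)du. \tag{4.7}$$
The first integrals run along $u=b(i\kappa)$, $|\kappa|\le\kappa_j$. With $\lambda=\lambda(u)$ we have
$$\Big(\frac1{z-u}-\frac1{z-1}\Big)du=\frac{2u\,d\lambda}{(z-1)(z-u)} .$$
Pair $u=b(k)$ with $u=b(-k)$, and use (4.3) and $m'=-4\kappa\Lambda'$. This turns (4.7) into the first formula of (4.4).

For real $k$ we have $b(k)b(-k)\le1$, so $\operatorname{Re}(z^2/\Pi)\ge0$ when $z=is$ and $s>1$. By (4.6) and Fatou's lemma, $\nu_q$ is finite. Dominated convergence now gives the second formula of (4.4).

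We record a consequence. Let $Z=\{b(\pm k):\lambda\in I\}$, and let $Z'$ be the corresponding set for a slightly larger interval. For $z\in\mathbb C_+$ near $Z$, (4.4) and (4.7) give
$$\log E(z)=\frac i\pi\int_{Z'}\frac{\log|A(u)|}{z-u}\,du+O(\|q\|^2),\qquad \int_{Z'}\log|A|\,du\lesssim\|q\|^2. \tag{4.8}$$
The first term has nonnegative real part, so
$$|E(z)|\gtrsim1\quad\text{near }Z. \tag{4.9}$$
Moreover, (3.7), (4.8) and the weak $(1,1)$ bound for the Hilbert transform show that $\tilde M(q)\to1$ in measure on $I$ as $\|q\|\to0$.

**Step 3: extension of $r_q$.** Let $q_n\in L^2_c$ converge to $q$ in $L^2$. Cut $q_n$ at $\pm y$ into left, central and right parts. By Lemma 3.1,
$$M(q_n)=M(q_n^r)(1+o(1))M(q_n^c)(1+o(1))M(q_n^l), \tag{4.10}$$
where $o(1)$ refers to $y\to\infty$ and is uniform in $n$ and $\lambda\in I$. Also $\|q_n^l\|+\|q_n^r\|=o(1)$. The same formula holds for $\tilde M$, after conjugating the two outer factors by diagonal unitary matrices.

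These outer factors tend to $1$ in measure. The middle factor is bounded in measure, because $\int_I\log\|M(q_n^c)\|\,d\lambda\lesssim1$. Thus $\tilde M(q_n)-\tilde M(q_n^c)\to0$ in measure as $y\to\infty$, uniformly in $n$. For fixed $y$, $\tilde M(q_n^c)$ converges uniformly on $I$, by (3.2). So $\tilde M(q_n)$ is Cauchy in measure. This holds for every approximating sequence, which gives the continuous extension of $\tilde M$ and of $r_q$.

For fixed large $y$, (4.10) and (3.7) also give
$$0\le\log|A(q_n)|\le C_y+\log|A(q_n^l)|+\log|A(q_n^r)| .$$
The last two terms are $o(1)$ in $L^1(I)$. So $\log|A(q_n)|$ is uniformly integrable, and $\mu_{q_n}\to\mu_q$ in total variation on compact subsets of $(0,\infty)$.

The negative eigenvalues converge as well. Along a subsequence, $\nu_{q_n}$ therefore converges vaguely to $\nu=\nu_q+\alpha\delta_0$ for some $\alpha\ge0$. Passing to the limit gives $\mathcal N(z;q)=\int d\nu/\Pi$, and (4.6) gives $\nu(\mathcal K)=\|q\|^2$.

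**Step 4: no mass at the threshold.** It remains to prove that $\alpha=0$. Let $z=1+se^{i\pi/4}$ with $s\to0$. Then $|z-1|^2\le2|\Pi(z,k)|$ on $\mathcal K$, so
$$\alpha=\alpha(q)=\lim_{s\to0}\,(z-1)^2\mathcal N(z;q),\qquad 0\le\alpha(q)\le\|q\|^2 .$$
Fix $p\in C_c^\infty$. For $0\le\tau\le1$,
$$\frac d{d\tau}\log\Delta(\lambda;q-\tau p)=\operatorname{tr}\big(|p|^{1/2}(R_{q-\tau p}(\lambda)-R_0(\lambda))|p|^{1/2}\operatorname{sgn}p\big).$$
For each of the two resolvents write
$$R(\lambda)=R(i)+(\lambda-i)R(i)\big(1+(\lambda-i)R(\lambda)\big)R(i).$$
The operators $|p|^{1/2}R(i)$ and $R(i)|p|^{1/2}$ are Hilbert–Schmidt. So the second terms contribute $O(1/\operatorname{Im}\lambda)$ to the trace. The difference of the first terms contributes $O(1)$, by the resolvent identity.

Since $\operatorname{Im}\lambda\sim s^2/4$, we get $\log E(z;q)-\log E(z;q-p)=O(s^{-2})$. Hence $\alpha(q)=\alpha(q-p)\le\|q-p\|^2$. As $p$ is arbitrary, $\alpha(q)=0$. $\square$

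By (2.2) and continuity, $\nu_q$ is unchanged under $q\mapsto q(-\cdot)$. From (4.1) and continuity,
$$r_{q(\cdot+y)}=\exp\Big(iky+i\gamma\int_0^yq\Big)\,r_q. \tag{4.11}$$

**Proposition 4.2 (rigidity).** *If $Q\in L^2$ and $\Lambda(\kappa)$ is an eigenvalue of $L_Q$, then $\|Q\|^2\ge m(\kappa)$. If equality holds, then $Q=Q_\kappa(\cdot-x_0)$. Here $x_0$ is the unique maximum point of $|\psi(\cdot+i)|$, and $\psi$ is the eigenfunction.*

*Proof.* The inequality follows from (4.4). Assume equality, and normalize $\|\psi\|=1$. Under $Q\mapsto Q+\tau h$, the simple eigenvalue $\lambda$ has derivative $-\int h|\psi|^2$. Since $dm/d\Lambda=-4\kappa$, minimality gives
$$Q=2\kappa|\psi|^2 .$$
Thus $Q\in H^1$, $\psi'\in\mathcal D$, and $(L_Q-\lambda)\psi'=2\kappa(|\psi|^2)'\psi$.

With $F$ as in Lemma 2.2, put $S(x)=\int_x^{\infty}F$, integrating along horizontal rays. This function is bounded and holomorphic in $|\operatorname{Im}x|<1$. By (2.5),
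$$S(x+i)-S(x-i)=-2i|\psi(x)|^2 .$$
The function $u=S(\cdot-i)\psi$ belongs to $\mathcal D$, and
$$(L_Q-\lambda)u=iF(\cdot-i)\psi-i|\psi|^2\psi(\cdot+2i)=i\big(F(\cdot-i)-F(\cdot+i)\big)\psi=2(|\psi|^2)'\psi .$$
By simplicity, $\psi'=(\kappa S(\cdot-i)+\beta)\psi$ for a constant $\beta$. Evaluating on $\operatorname{Im}x=1$ gives $S''=2(\kappa S+\operatorname{Re}\beta)S'$ on $\mathbb R$.

Now $S(-\infty)=1$, $S(+\infty)=0$ and $S'(\pm\infty)=0$. So $S'=\kappa S(S-1)$, that is, $S=(1+e^{\kappa(x-x_0)})^{-1}$. Hence
$$Q=-2\kappa\operatorname{Im}S(\cdot+i)=Q_\kappa(\cdot-x_0),\qquad |\psi(x+i)|^2=\tfrac\kappa4\operatorname{sech}^2\tfrac{\kappa(x-x_0)}2.\qquad\square$$

## 5. Motion of the radiation

**Proposition 5.1.** *For every $L^2$ solution and $|t|\ge1$, there is a real number $\beta(t)=O(|t|^{1/2})$ such that*
$$r_{q(t)}=e^{it\omega(k)+i\beta(t)\gamma}\,r_{q_0}.$$

*Proof.* **Step 1: a bound for scattering solutions.** We claim that for $q\in L_c^2$,
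$$\sup_x\int_I\frac{|\varphi_\pm(x)|^2}{|A|^2}\,d\lambda\lesssim1. \tag{5.1}$$
Let $u\in C_c^\infty$ and $h_\epsilon=(1-qR_0(\lambda\pm i\epsilon))^{-1}u$. Then $R_q(\lambda\pm i\epsilon)u=R_0(\lambda\pm i\epsilon)h_\epsilon$, and the $h_\epsilon$ have a common compact support. As $\epsilon\downarrow0$ they converge in $L^2$ to some $h$. Indeed, the kernels converge locally in $L^2$ by (3.1), and the limiting determinant is nonzero because $|E|=|A|\geq1$.

By (3.4), $\langle u,\varphi_\pm/M_{\pm\pm}\rangle=\langle h,e_\pm\rangle$. By Plancherel's theorem,
$$|\langle h,e_+\rangle|^2+|\langle h,e_-\rangle|^2=\lim_{\epsilon\downarrow0}2\epsilon\|R_q(\lambda\pm i\epsilon)u\|^2 .$$
By Fatou's lemma and the spectral theorem, the integral of this quantity over $I$ is $\lesssim\|R_q(i)u\|^2\lesssim\|u\|_{L^1}^2$. Letting $u$ approach a point mass proves (5.1).

**Step 2: a differential inequality.** Let $q\in C_c^\infty$, and let $\psi$ be a solution for $q$ with amplitudes $c^l,c^r$. Its two representations by $G^\pm$ show that Lemma 2.1 applies. So $iH\psi$ has source $q\,iH\psi+X(q)\psi$. Its amplitudes are $iPc^l$ and $iPc^r$, where $P=\operatorname{diag}(p_+,p_-)$. Green's formula gives
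$$M^*\sigma PM-\sigma P=\int\Phi^*X(q)\Phi\,dx .$$
Along a $C^1$ curve of such potentials with common compact support, Green's formula also gives $M^*\sigma\dot M=i\int\Phi^*\dot q\,\Phi\,dx$. Writing $\dot q=X(q)+g$, we obtain
$$\dot M=i[P,M]+iM\sigma\int\Phi^*g\Phi\,dx .$$
Since $|\det M|=1$, this and (2.3) imply $|\dot\rho-i\omega\rho|\le|A|^{-2}\int|g\varphi_+\varphi_-|\,dx$. By (5.1),
$$\|\dot\rho-i\omega\rho\|_{L^1(I)}\lesssim\|g\|_{L^1}. \tag{5.2}$$

**Step 3: cutting off a smooth solution.** Let $q$ be an $H^\infty$ solution. Put $q_n=\chi_nq$, where $\chi_n=\chi(x/n)$ and $\chi\in C_c^\infty$ equals $1$ near $0$. Then
$$g_n:=\dot q_n-X(q_n)=i[\chi_n,\omega(D)]q+(\chi_n^2-\chi_n)(q^2)_x+(\chi_n^2)_xq^2 .$$
The last two terms tend to $0$ in $L^1$. Since $|\omega(k+l)-\omega(k)|\lesssim|l|(1+|k|+|l|)$, the first is $O(n^{-1}\|q\|_{H^1})$ in $L^2$. It obeys the same bound after multiplication by $x/n$, because
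$$\tfrac xn[\chi_n,\omega(D)]=[\tfrac xn\chi_n,\omega(D)]-\tfrac in\omega'(D)\chi_n .$$
By Cauchy–Schwarz, its $L^1$ norm is $O(n^{-1/2}\|q\|_{H^1})$. For fixed $t$, (5.2) now gives
$$r_{q_n(t)}-e^{it\omega+i\beta_n\gamma}r_{q_n(0)}\to0\ \text{ in }L^1(I),\qquad \beta_n=\int_0^\infty(q_n(0)-q_n(t))\,dx .$$

To bound $\beta_n$, let $\ell=|t|^{1/2}\le n$ and $\vartheta=\chi_n\theta(x/\ell)$. Here $\theta$ is smooth, equal to $0$ on $x\le0$, and equal to $1$ on $x\ge1$. Replacing $1_{x>0}\chi_n$ by $\vartheta$ changes $\beta_n$ by $O(\ell^{1/2})$. Since $|\omega(k)|\le k^2$,
$$\Big|\frac d{dt}\int\vartheta q\,dx\Big|\le\|\vartheta''\|\,\|q\|+\|\vartheta'\|_{L^\infty}\|q\|^2\lesssim\ell^{-1},$$
with $\ell$ held fixed. Thus $|\beta_n|\lesssim|t|^{1/2}$, with a constant depending only on $\|q_0\|$.

Let $n\to\infty$ along a subsequence and use Theorem 4.1. This proves the proposition for smooth solutions. A second limit, using well-posedness, proves it for $L^2$ solutions. $\square$

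**Lemma 5.2 (causality).** *There is $\eta>0$, depending only on $I$, with the following property. For $q\in L^2_c$, the function $r_q-r_{q1_{x>0}}$ extends continuously to the rectangle $I+i[0,\eta]$ and holomorphically to its interior, and there*
$$|r_q-r_{q1_{x>0}}|\lesssim1/\operatorname{Im}\lambda .$$
*The constant does not depend on the support of $q$.*

*Proof.* Continue $\xi_\pm$ analytically in $\lambda$. For small $\operatorname{Im}\lambda>0$, both $\xi_-$ and $\bar\xi_+$ lie in $\Sigma$. Put $\varpi=i(-a'(\xi_+)a'(\xi_-))^{-1/2}$ and $\mathcal T_q=q+qR_q(\lambda)q$. By (3.4), the required continuation of $\rho_q$ is
$$\rho_q=\varpi\,\langle e^{i\bar\xi_+x},\mathcal T_q\,e^{i\xi_-x}\rangle .$$
With $q^r=q1_{x>0}$ and $q^l=q-q^r$, the resolvent identity gives
$$\mathcal T_q-\mathcal T_{q^r}=(1+q^rR_{q^r})(q^l+q^lR_qq^l)(1+R_{q^r}q^r).$$
Let $\varphi_\zeta$, $A$ and $E$ refer to the potential $q^r$, and put $z_1=e^{-2\bar\xi_+}$, $z_2=e^{-2\xi_-}$. By (3.5),
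$$\overline{A(z_1)}A(z_2)=\overline{E(z_1)}E(z_2)\,e^{-i\gamma\int_0^\infty q}.$$
This exponential cancels the one in (4.1). Using (3.4) again,
$$r_q-r_{q^r}=\varpi\,\frac{\langle\varphi_{\bar\xi_+},(q^l+q^lR_q(\lambda)q^l)\varphi_{\xi_-}\rangle}{\overline{E(z_1)}\,E(z_2)}. \tag{5.3}$$
The denominator is bounded below by (4.9). Since $q^r$ is supported in $x\geq0$, formula (3.2) shows that on $x<0$,
$$|\varphi_\zeta(x)|\lesssim e^{|\operatorname{Im}\zeta|x}+e^{\pi x}\lesssim e^{|\operatorname{Im}\zeta|x}.$$
Hence the term containing $R_q(\lambda)$ is $O(1/\operatorname{Im}\lambda)$. Since $|\operatorname{Im}\xi_\pm|\gtrsim\operatorname{Im}\lambda$, Cauchy–Schwarz bounds the other term by $O((\operatorname{Im}\lambda)^{-1/2})$. $\square$

**Proposition 5.3.** *Let $q$ be an $L^2$ solution and $V\in\mathbb R$. Suppose that $\pm(v(k)-V)>0$ on $I$. Then*
$$\liminf_{t\to\pm\infty}\mu_{q(t)1_{x>Vt}}(I)\ge\mu_{q_0}(I).$$

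*Proof.* Put $p_t=q(t,\cdot+Vt)$ and $p_t^r=p_t1_{x>0}$. By Proposition 5.1, (4.11) and Cauchy–Schwarz,
$$r_{p_t}=e^{i\Theta_t}r_{q_0},\qquad \Theta_t=t(\omega(k)+Vk)+\tilde\beta(t)\gamma,\qquad \tilde\beta(t)=O(|t|^{1/2}).$$
For large $|t|$ and some $c_0>0$, we have on $I$
$$\partial_\lambda\Theta_t=t(V-v(k))\gamma+O(|t|^{1/2})\le-2c_0|t| .$$
After decreasing $\eta$, it follows that $|e^{-i\Theta_t}|\le e^{-c_0|t|\operatorname{Im}\lambda}$ on $I+i[0,\eta]$.

Let $h$ be a polynomial vanishing at the endpoints of $I$. For $p\in L^2_c$, move the contour to the other three sides of the rectangle. Lemma 5.2 gives
$$\Big|\int_Ih\,e^{-i\Theta_t}(r_p-r_{p1_{x>0}})\,d\lambda\Big|\lesssim_h|t|^{-1}.$$
By Theorem 4.1 and $|r|\le1$, this extends to all $p$ in a ball of $L^2$, and in particular to $p=p_t$. Such polynomials are dense in $L^2(I)$. Therefore
$$e^{-i\Theta_t}r_{p_t^r}\rightharpoonup r_{q_0}\quad\text{weakly in }L^2(I).$$
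On $\{|r|\le1\}$, the functional $r\mapsto-\int_Ik\log(1-|r|^2)\,d\lambda$ is convex, and it is lower semicontinuous by Fatou's lemma. So it is weakly lower semicontinuous. By (4.2) and (4.11), this is the claim. $\square$

## 6. Motion of the bound states

**Proposition 6.1.** *For an $L^2$ solution, the negative eigenvalues of $L_{q(t)}$ do not depend on $t$. Let $\psi(t)$ be a normalized eigenfunction with eigenvalue $\lambda=\Lambda(\kappa)$, and put $f(t)=\psi(t,\cdot+i)$. There are $C,\eta>0$ such that*
$$|f(t,x)|\le C\exp\big(C|t|^{2/3}-\eta|x-c(\kappa)t|\big). \tag{6.1}$$

*Proof.* First let $q$ be an $H^\infty$ solution. Locally in time, the simple eigenvalue and a normalized eigenfunction are $C^1$. All $x$-derivatives of $\psi$ lie in $\mathcal D$. Differentiating the eigenvalue equation and using Lemma 2.1 gives
$$(L_q-\lambda)(\psi_t-iH\psi)=\dot\lambda\psi .$$
Hence $\dot\lambda=0$ and $\psi_t=iH\psi+\alpha(t)\psi$. The set of times at which a given $\lambda<0$ is an eigenvalue is thus open and closed. On the line $\operatorname{Im}x=1$, the equation becomes
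$$f_t=i(2\lambda D-D^2+K*q)f+\alpha f .$$
Since $K*q$ is real and $\|f\|=1$, the number $\alpha$ is purely imaginary.

Let $\zeta,\bar\zeta$ be the two roots of $a=\lambda$ in $|\operatorname{Im}\xi|\le\pi$. The multiplier
$$\frac{(\xi-\zeta)(\xi-\bar\zeta)e^{-\xi}}{a(\xi)-\lambda}$$
is holomorphic and decays exponentially on this closed strip. So its kernel $h$ satisfies $|h|\lesssim K$. Since $(a(D)-\lambda)\psi=q\psi$, Cauchy–Schwarz and (2.4) give
$$|(D-\zeta)(D-\bar\zeta)f|=|h*(q\psi)|\lesssim(K*q^2)^{1/2}|f| .$$
Use this to eliminate $D^2f$ from the evolution equation. Because $2(\operatorname{Re}\zeta-\lambda)=1-\operatorname{Re}b(i\kappa)=c(\kappa)$, we find
$$\big|(\partial_t+c(\kappa)\partial_x)\log|f|\big|\lesssim(K*q^2)^{1/2}.$$
The right side has $L^2_x$ norm $\|q_0\|$. Thus
$$d(x)=\log|f(t,x+c(\kappa)t)|-\log|f(0,x)|$$
satisfies $\|d\|\lesssim|t|$. It is also $\pi$-Lipschitz, so $\|d\|_{L^\infty}^3\lesssim\|d\|^2$. Hence
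$$|f(t,x+c(\kappa)t)|\le e^{C|t|^{2/3}}|f(0,x)| . \tag{6.2}$$
The constant is locally uniform in $\lambda$ and $\|q_0\|$. By well-posedness and norm resolvent continuity, both (6.2) and the conservation of eigenvalues extend to $L^2$ solutions.

It remains to prove exponential decay at $t=0$. For small $\eta>0$, the kernel of $R_0(\lambda)$ lies in $e^{-\eta|x|}L^2$. Put $W=\min(e^{\eta|x|},n)$. From $\psi=R_0(\lambda)q_0\psi$ we get
$$\|W\psi\|_{L^\infty}\lesssim\|q_0W\psi\|\le\|q_01_{|x|>y}\|\,\|W\psi\|_{L^\infty}+C_y .$$
Take $y$ large and let $n\to\infty$. Then $|\psi(0,x)|\le Ce^{-\eta|x|}$. By (2.4) the same bound holds for $f(0,x)$. $\square$

By (2.4) and the $H^1$ bound on $\psi$, we also have
$$|\psi(t,x)|^2\lesssim\|\psi(t)\|_{L^2(x,x+1)}\lesssim|f(t,x)| . \tag{6.3}$$

## 7. Proof of Theorem 1

Put $\mu=\mu_{q_0}$, $c_j=c(\kappa_j)$ and $m_j=m(\kappa_j)$. The mass identity in the theorem is (4.4). Define a measure on the velocity line by
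$$\mathfrak m=\sum_jm_j\delta_{c_j}+v_*\mu .$$
Its total mass is $\|q_0\|^2$. The $c_j$ are distinct and positive. The measure $v_*\mu$ has no atoms and is carried by $(-\infty,0)$.

**Step 1: the velocity distribution of the mass.** Fix $V$, and put $p_t=q(t)1_{x>Vt}$. Let $t\to\pm\infty$. If $\pm(c_j-V)>0$, then (6.1) and (6.3) give
$$\|(L_{p_t}-\Lambda(\kappa_j))\psi_j(t)\|\le\|q_0\|\sup_{x<Vt}|\psi_j(t,x)|\to0 .$$
So $L_{p_t}$ has an eigenvalue tending to $\Lambda(\kappa_j)$. Apply (4.4) to $p_t$, keep finitely many of these eigenvalues, and use Proposition 5.3. Exhausting the eigenvalues and the intervals $I$, we get
$$\liminf_{t\to\pm\infty}\int_{x>Vt}q^2\,dx\ge\mathfrak m(\{u:\pm(u-V)>0\}).$$
The solution $q(-t,-x)$ has the same $\mathfrak m$. Applying the lower sign to it gives
$$\liminf_{t\to+\infty}\int_{x<Vt}q^2\,dx\ge\mathfrak m((-\infty,V)).$$
From now on $t\to+\infty$. If $V$ is not an atom, the lower bounds for the two half-lines add up to the conserved mass. Both are therefore limits. It follows that
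$$\int g(x/t)\,q^2\,dx\to\int g\,d\mathfrak m\qquad\text{for all bounded continuous }g. \tag{7.1}$$

For $V<0$ we obtain more. The total mass of $\nu_{q(t)1_{x<Vt}}$ tends to $\mu(\{v<V\})$. By the reflected Proposition 5.3, these measures dominate $\mu$ in the limit on every compact interval in $\{v<V\}$. The portmanteau theorem gives
$$\nu_{q(t)1_{x<Vt}}\to\mu|_{\{v<V\}}\quad\text{weakly}. \tag{7.2}$$

**Step 2: the solitons.** Let $x_j(t)$ be a maximum point of $|f_j(t)|$. We have
$$|\Lambda(\kappa_j)|\le\int q|\psi_j|^2\,dx\le\|q_0\|\,\|\psi_j\|_{L^\infty}.$$
So $|f_j(t,x_j(t))|\gtrsim1$ by (6.3). Then (6.1) gives $x_j(t)=c_jt+O_j(t^{2/3})$.

Given $t_n\to\infty$, pass to a subsequence along which
$$q(t_n,\cdot+x_j(t_n))\rightharpoonup Q\ \text{ in }L^2,\qquad \psi_j(t_n,\cdot+x_j(t_n))\rightharpoonup\psi\ \text{ in }\mathcal D .$$
The eigenfunctions converge locally uniformly on $\mathbb R$ and on $\mathbb R+i$. Thus $L_Q\psi=\Lambda(\kappa_j)\psi$, and $|\psi(\cdot+i)|$ has a positive maximum at $0$.

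By (7.1), $\|Q\|^2\le\mathfrak m(\{c_j\})=m_j$. Proposition 4.2 forces $Q=Q_{\kappa_j}$ and $\|Q\|^2=m_j$. The limit does not depend on the sequence, so
$$q(t,\cdot+x_j(t))\rightharpoonup Q_{\kappa_j}. \tag{7.3}$$
By (4.4), we also get $\nu_{Q_{\kappa_j}}=1_{\kappa<\kappa_j}m'(\kappa)\,d\kappa$.

**Step 3: subtracting the solitons.** For finite $J\le N$, put $w_J=q-\sum_{j\le J}Q_{\kappa_j}(\cdot-x_j(t))$. The centres separate linearly in $t$. Expanding the square and using (7.1) and (7.3) gives
$$\int g(x/t)\,w_J^2\,dx\to\int g(v)\,d\mu+\sum_{j>J}m_jg(c_j). \tag{7.4}$$
Since $|Q_\kappa'|\lesssim Q_\kappa$ for $\kappa\le\kappa_1$, we also have
$$\|q-w_J\|_{L^2(x<0)}\to0,\qquad \limsup_{t\to\infty}\|q-w_J\|_{H^1}\le C, \tag{7.5}$$
with $C$ independent of $J$.

Next we claim that if $p_n\rightharpoonup0$ in $L^2$, $Q\in L^2$, and $s$ is large in terms of their norms, then
$$\mathcal N(is;Q+p_n)-\mathcal N(is;Q)-\mathcal N(is;p_n)\to0 .$$
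Expand $\log\Delta$ in traces. The series converges uniformly in $n$, so it suffices to treat each mixed term. The mixed quadratic term is a bounded linear functional of $p_n$, and tends to $0$. After cycling the trace, every other mixed term contains the factor $QR_0p_nR_0$ and a further Hilbert–Schmidt factor. Now $QR_0$ is Hilbert–Schmidt, and $R_0^*p_n\to0$ strongly by Rellich's theorem. So $\|QR_0p_nR_0\|_{HS}\to0$, which proves the claim.

The function $\mathcal N$ is translation invariant. By Propositions 5.1 and 6.1, $\nu_{q(t)}=\nu_{q_0}$. Applying the claim $J$ times gives, for $s\ge s_0$,
$$\mathcal N(is;w_J(t))\to\int\frac{d\mu}{\Pi(is,k)}+\sum_{j>J}\int_0^{\kappa_j}\frac{m'(\kappa)\,d\kappa}{\Pi(is,i\kappa)}. \tag{7.6}$$

If $N<\infty$, put $N(t)=N$. Otherwise, since $\sum m_j<\infty$, a diagonal argument lets us choose $N(t)\to\infty$ slowly. In either case $w=w_{N(t)}$ satisfies (7.5), and it satisfies (7.4) and (7.6) without the sums over $j>J$. We require (7.6) only for rational $s\geq s_0$.

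This proves the first limit in assertion 1. Since $v_*\mu$ has no atoms, the distribution functions converge uniformly. This gives the $L^2$ statements in assertion 3. If $q_0\in H^1$, the conservation laws bound $q(t)$ in $H^1$ uniformly in time [ABFS]. By (7.5), $w$ is then bounded in $H^1$, and
$$\|w\|_{L^\infty}^2\lesssim\|w\|_{H^1}\sup_y\|w\|_{L^2(y,y+1)}\to0 .$$

**Step 4: the frequencies of the radiation.** Let $\mu'$ be a finite measure on $[0,\infty)$. Suppose that a family $p_t$ satisfies
$$\sup_y\|p_t\|_{L^2(y,y+1)}\to0,\qquad \|p_t\|^2\to\mu'([0,\infty)),\qquad \mathcal N(is;p_t)\to\int\frac{d\mu'}{\Pi(is,k)}$$
for all large rational $s$. We claim that the image of $|\hat p_t|^2dk$ under $k\mapsto|k|$ converges weakly to $\mu'$.

By Sobolev embedding on unit intervals, $\|R_0(\lambda)p_t\|_{op}\to0$. So (4.5) shows that every vague limit $\mu''$ has $\int d\mu''/\Pi=\int d\mu'/\Pi$ at the points $z=is$. By analyticity this holds for all $z\notin[0,\infty)$. By (4.3) and Stieltjes inversion on $(1,\infty)$, the two measures agree on $(0,\infty)$, and hence also at $0$. The total masses converge, so the claim follows.

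Taking $p_t=w(t)$ gives the second limit in assertion 1.

For assertion 2, write $P_1=1_{x<Vt}$ and $P_2=1_{v(D)<V}$. If $V\ge0$, then $P_2=1$, and assertion 3 applies. If $V<0$, then $P_1w=P_1q+o(1)$ in $L^2$. By (7.2) and (4.4), the claim applies to $p_t=P_1q(t)$ with $\mu'=\mu|_{\{v<V\}}$. Hence $\|(1-P_2)P_1w\|\to0$, and
$$\langle P_2w,P_1w\rangle=\|P_1w\|^2+o(1).$$
By assertion 1, both $\|P_1w\|^2$ and $\|P_2w\|^2$ tend to $\mu(\{v<V\})$. Therefore $\|P_1w-P_2w\|\to0$. This completes the proof of Theorem 1. $\square$

### Proof of Corollary 2

(a) The equivalence follows from assertion 3 and (7.3). If $q_0\le0$, then $L_{q_0}\ge0$. If $q_0\in L^1$ and $\int q_0>0$, take $u_n=u(x/n)$ with $\hat u\in C_c^\infty$ and $u(0)=1$. Then $\langle u_n,L_{q_0}u_n\rangle\to-\int q_0<0$.

(b) Apply (7.1) to the travelling wave itself. It shows that $\Lambda(\kappa)$ is the only negative eigenvalue of $L_{Q_\kappa}$. By norm resolvent continuity, nearby data have $|\kappa_1-\kappa|<\varepsilon$ and $c_j<\varepsilon/2$ for $j\ge2$. Now use (7.4) with $J=1$.

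(c) Precompactness modulo translations and (7.1) force $\mathfrak m$ to be a single atom. Thus $\|q_0\|^2=m(\kappa_1)$, and Proposition 4.2 applies. $\square$
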